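\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Inv}{Invariant}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\Repair}{\textsc{Repair}}

\title{Decremental APSP in Directed Graphs in $\tilde O(mn)$ Time\\ Versus an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study all-pairs shortest paths (APSP) in a directed graph with $n$ vertices, $m$ edges and weights in $[1,W]$ from which an adversary deletes edges.

Bernstein [STOC'13] maintains $(1+\eps)$-approximate distances in total time $\tilde O(mn\log W/\eps)$, provided that the adversary is oblivious. Against an adaptive adversary, the best known bound is $m^{1+o(1)}n\log W/\eps$. It comes from the recent single-source interior point method of Cui, Li, Miao and Wang, which does not report paths. For exact distances in unweighted graphs, the best known deterministic bound is $O(n^3\log^3 n)$, due to Evald, Fredslund-Hansen, Probst Gutenberg and Wulff-Nilsen [ICALP'21].

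We give two combinatorial data structures:
\begin{itemize}
\item A deterministic structure maintains exact distances and paths in unweighted graphs in $O(n^3\log n)$ total time and $O(n^2)$ space.
\item As our main result, a Las Vegas structure maintains $(1+\eps)$-approximate distances and paths in weighted graphs in $\tilde O(mn\log W/\eps)$ total time against an \emph{adaptive} adversary.
\end{itemize}
The second bound matches Bernstein's up to polylogarithmic factors, for every density. It holds even if the adversary knows all random bits in advance: with probability at least $1-2^{-n}$, a single random seed is good for all graphs and all deletion sequences.
\end{abstract}

\section{Introduction}

A dynamic shortest path structure answers distance queries while the underlying graph changes. An important use of such structures is inside other algorithms. In the multiplicative weights approach to multicommodity flow, for example, one repeatedly asks for a short path and then makes its edges longer~\cite{Mad10}. The updates then depend on earlier answers, and an analysis that assumes a fixed update sequence no longer applies. For all-pairs shortest paths (APSP) in directed graphs, the fastest structure has so far needed exactly this assumption. We show that it can be dropped at a polylogarithmic cost.

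\subsection{Problem Definition}

The input is a directed graph $G=(V,E)$ with $n$ vertices, at most $m$ edges and integer weights in $[1,W]$, where $m\ge n$ and $W\ge2$. The graph is \emph{decremental}: its edges are deleted one at a time. Write $d(u,v)$ for the current distance from $u$ to $v$. We support the operations
\begin{itemize}
\item $\textsc{Delete}(e)$: remove the edge $e$;
\item $\textsc{Dist}(u,v)$: return a value $\tilde d(u,v)$ with $d(u,v)\le\tilde d(u,v)\le(1+\eps)d(u,v)$;
\item $\textsc{Path}(u,v)$: return a walk from $u$ to $v$ of length at most $\tilde d(u,v)$, if this value is finite.
\end{itemize}
The \emph{exact} problem has $\eps=0$. The \emph{total update time} is the time spent on initialization and on all deletions together. The notation $\tilde O$ hides factors polylogarithmic in $m/\eps$.

An \emph{oblivious} adversary chooses the deletions in advance, whereas an \emph{adaptive} one sees the answers to earlier queries. Our adversary is stronger still. It may read all random bits of the data structure before it chooses the graph and the deletions.

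\subsection{Prior Work}

One tree of Even and Shiloach~\cite{ES81} per source solves the exact unweighted problem in $O(mn^2)$ total time. Baswana, Hariharan and Sen~\cite{BHS07} used random sampling to obtain $\tilde O(n^3)$ for exact distances and $\tilde O(\sqrt m\,n^2/\eps)$ for approximate ones. Bernstein~\cite{Ber16} reached $\tilde O(mn\log W/\eps)$ for approximate distances in weighted graphs. His structure routes long paths through random hubs, and its analysis requires an oblivious adversary. Karczmarz and Łącki made it Las Vegas under the same assumption~\cite{KL19}, and they gave a deterministic structure with total time $\tilde O(n^3\log W/\eps)$~\cite{KL20}. Under the online matrix-vector conjecture, the factor $mn$ cannot be improved polynomially when queries take polylogarithmic time~\cite{HKNS15}.

Our starting point is the work of Evald, Fredslund-Hansen, Probst Gutenberg and Wulff-Nilsen~\cite{EFPW21} on unweighted graphs. They gave deterministic path-reporting structures with total time $O(n^3\log^3n)$ for exact distances and $\tilde O(\sqrt m\,n^2/\eps)$ for approximate ones. They also gave a Las Vegas structure for approximate distances that takes $\tilde O(m^{2/3}n^{5/3}/\eps+n^{8/3}/(m^{1/3}\eps^2))$ time against an adaptive adversary. Finally, they observed that an explicit exact distance matrix can undergo $\Omega(n^3)$ changes.

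Very recently, Cui, Li, Miao and Wang~\cite{CLMW26} maintained approximate \emph{single-source} distances deterministically in total time $m^{1+o(1)}\log W/\eps$. Running $n$ copies of their structure gives the best previous bound for approximate APSP against an adaptive adversary. Their method is an interior point method, its $m^{o(1)}$ overhead comes from dynamic minimum-ratio cuts, and under deletions it maintains distances only. Further related work is discussed in Appendix~\ref{app:related}.

\subsection{Our Contributions}

We first remove two logarithmic factors from the exact bound of~\cite{EFPW21}, with a simpler structure.

\begin{theorem}\label{thm:exact}
The exact distance matrix of a decremental simple unweighted directed graph can be maintained explicitly and deterministically in $O(n^3\log n)$ total time and $O(n^2)$ space. A shortest path can be reported in time proportional to its length.
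\end{theorem}

Our main result attains Bernstein's bound without any assumption on the adversary.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1/2$. There is a data structure for $(1+\eps)$-approximate APSP in decremental weighted directed graphs whose only randomness is a seed of $\tilde O(n^2)$ bits, drawn knowing only $n$ and $\eps$.
\begin{enumerate}
\item For every seed, all answers are correct. \textsc{Dist} takes constant time and \textsc{Path} takes $\tilde O(1)$ time per reported edge.
\item With probability at least $1-2^{-n}$ over the seed, the total update time is
\[
\tilde O(mn\log W/\eps)
\]
simultaneously for all $n$-vertex graphs and all deletion sequences.
\end{enumerate}
\end{theorem}

In particular, the bound holds against an adaptive adversary. Fixing a good seed also gives a non-uniform deterministic structure with the same bound.

Compared with~\cite{CLMW26}, the overhead drops from $m^{o(1)}$ to polylogarithmic, and paths can be reported. Compared with the path-reporting structure of~\cite{EFPW21}, the improvement is polynomial unless the graph is very dense. For sparse graphs it is from $\tilde O(n^{2.5}/\eps)$ to $\tilde O(n^2/\eps)$. Table~\ref{tab:results} lists the bounds.

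\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
Total time & Approximation & Guarantee & Reference\\\hline
$O(n^3\log^3n)$ & exact, unweighted & deterministic & \cite{EFPW21}\\
$O(n^3\log n)$ & exact, unweighted & deterministic & \textbf{Theorem~\ref{thm:exact}}\\\hline
$\tilde O(mn\log W/\eps)$ & $1+\eps$ & oblivious & \cite{Ber16}\\
$\tilde O(\sqrt m\,n^2/\eps)$ & $1+\eps$, unweighted & deterministic & \cite{EFPW21}\\
$\tilde O(m^{2/3}n^{5/3}/\eps+n^{8/3}/(m^{1/3}\eps^2))$ & $1+\eps$, unweighted & adaptive & \cite{EFPW21}\\
$m^{1+o(1)}n\log W/\eps$ & $1+\eps$ & deterministic & \cite{CLMW26}\\
$\tilde O(mn\log W/\eps)$ & $1+\eps$ & adaptive & \textbf{Theorem~\ref{thm:main}}\\\hline
\end{tabular}
\caption{Decremental APSP in directed graphs.}\label{tab:results}
\end{table}

Two gaps remain. We do not know how to construct a good seed deterministically, so a uniform deterministic $\tilde O(mn)$ bound is still open. Also, Theorem~\ref{thm:exact} is a factor $\log n$ above the $\Omega(n^3)$ lower bound.

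\subsection{Overview}

As in~\cite{BHS07,EFPW21}, we certify a long distance from $u$ to $v$ by a \emph{witness} $w$ and two shorter distances, from $u$ to $w$ and from $w$ to $v$. The difficulty is to find a new witness when the old one fails.

\paragraph{The Deterministic Exact Data Structure.}
Evald et al.\ draw witnesses from a separator that must stay valid over a whole range of distances. We use a separator for just one value. When the estimate for $(u,v)$ reaches $k$, one of the first $k-1$ BFS layers around $u$ has at most $n/(k-1)$ vertices. Any later $u$-to-$v$ path of length $k$ is already a shortest path at that moment, so it crosses this layer. One pass over the layer therefore suffices.

\paragraph{Maintaining Potentials.}
Our approximate estimates are lower bounds that obey the triangle inequality along every edge exactly. We call them \emph{potentials}. A search can be pruned against a potential without losing accuracy. This matters because we build $O(\log n)$ distance scales on top of each other, as King~\cite{King99} does, and cannot afford to multiply the error in each. Potentials are restored by ball growing, a technique that goes back to Awerbuch~\cite{Awe85}. It also underlies the separators of~\cite{EFPW21} and the analysis in~\cite{CLMW26}.

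\paragraph{The Randomized Approximate Data Structure.}
For each source, the witnesses are introduced in $O(\log n)$ random batches of doubling size. A witness searches forward only through vertices at which it improves on the earlier batches. Such pruning is familiar from Cohen's least-element lists~\cite{Coh97} and the clusters of Thorup and Zwick~\cite{TZ05}. Here the searches rely on inexact and changing estimates. We define them so that one batch still predicts the cost of the next.

\paragraph{Handling an Adaptive Adversary.}
We make no attempt to hide the samples. Instead we limit the damage that one sampled witness can do. If its search becomes expensive, we abandon the search and compare the witness with all $n$ targets directly. Each witness then costs $\tilde O(n/\eps)$ per source. A sampling argument in the style of Clarkson and Shor~\cite{CS89} shows that, on a fixed input, the total time exceeds $\tilde O((m+x)n/\eps)$ with probability $e^{-\Omega(x)}$. For polynomially bounded weights there are only $2^{\tilde O(m)}$ inputs. We can thus take $x=\tilde O(m)$ and apply a union bound over all of them, as in Adleman's theorem~\cite{Adl78}.

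\section{Definitions and Notation}\label{sec:notation}

The weight of an edge $(x,y)$ is $\ell(x,y)$. Parallel edges are allowed except in Section~\ref{sec:exact}, and $\ell(x,y)$ then refers to the copy under discussion. We use a word RAM with words of $O(\log(mW/\eps))$ bits.

Time step $0$ is the initialization and time step $t\ge1$ handles the $t$-th deletion. We write $X^{(t)}$ for an object $X$ at the end of step $t$. A statement without superscripts is meant to hold at the end of every step. Inequalities, minima and maxima of functions on $V$ are pointwise.

Let $\vol(v)$ be one plus the number of edges initially incident with $v$. We extend $\vol$ additively to sets and put $M=\vol(V)\le3m$.

A function on $V$ is \emph{monotone} if none of its values ever decreases. A \emph{potential} is a monotone function $p$ with $p(y)\le p(x)+\ell(x,y)$ for every current edge $(x,y)$. Equivalently, it is monotone and satisfies
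\[
p(v)\le p(x)+d(x,v)\qquad\text{for all }x,v\in V.
\]
Constants are potentials, and so is $\min\{d(u,\cdot),D\}$ for any constant $D$. Minima and maxima of potentials are potentials. If $p(u)=0$ then $p\le d(u,\cdot)$.

\section{Maintaining Potentials}\label{sec:pot}

Throughout this section, fix a number $D>0$ and a positive integer $\Lambda$. Let
\[
\eta=D/\Lambda,\qquad \sigma=\lfloor\log_2M\rfloor+1,\qquad \theta=\sigma\eta,
\]
and let $\lfloor z\rfloor_\eta$ denote $z$ rounded down to a multiple of $\eta$. Everything in this section is deterministic.

\subsection{Repairing a function}

Our first tool turns an arbitrary lower bound into a potential, at a small additive loss.

\begin{Lem}\label{lem:repair}
Let $g:V\to(-\infty,D]$ be a function that may change arbitrarily between time steps, with all changes reported. We can explicitly maintain a potential $q=\Repair(g)$ with values in $[0,D]$ such that
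\begin{enumerate}
\item $q\ge g-\theta$, and
\item $q\le H$ for every potential $H$ that satisfies $H\ge\max\{g,0\}$ at all times.
\end{enumerate}
There are $O(m\Lambda)$ changes to $q$. The total time is $\tilde O(m\Lambda)$ plus $O(1)$ per change of $g$.
\end{Lem}

\begin{proof}
Start with $q=0$. In each step, repeat the following while some vertex $v$ has $g(v)>q(v)+\theta$.

The reduced weights $\ell(x,y)+q(x)-q(y)$ are nonnegative, and the distances they induce are $d_q(x,v)=d(x,v)+q(x)-q(v)$. Let $X_r=\{x:d_q(x,v)\le r\eta\}$. Run Dijkstra's algorithm backwards from $v$ until the least integer $r\ge1$ with $\vol(X_r)\le2\vol(X_{r-1})$ is found. We have $r\le\sigma$, since otherwise $\vol(X_\sigma)>2^\sigma>M$. Now add $r\eta-d_q(x,v)$ to $q(x)$ for each $x\in X_r$.

This replaces $q$ by the maximum of $q$ and the function $x\mapsto q(v)+r\eta-d(x,v)$. Both satisfy the edge inequalities, so the new $q$ does too. Deletions only remove edge inequalities. For $H$ as in part 2,
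\[
H(x)\ge H(v)-d(x,v)\ge g(v)-d(x,v)\ge q(v)+r\eta-d(x,v).
\]
As $H$ is monotone, $q\le H$ is preserved. Taking $H=D$ shows that $q\le D$.

The operation takes $\tilde O(\vol(X_r))=\tilde O(\vol(X_{r-1}))$ time, and it raises each vertex of $X_{r-1}$ by at least $\eta$. A vertex can be raised by $\eta$ at most $\Lambda$ times. This gives both bounds, and part 1 holds when the loop ends.
\end{proof}

\subsection{Trackers}

A \emph{guide} is a function $F=\lfloor f\rfloor_\eta$, where $f$ is a potential with values in $[0,D]$. It is monotone and satisfies
\begin{equation}\label{eq:guide}
F(v)\le f(x)+d(x,v),\qquad f(x)<F(x)+\eta\qquad\text{for all }x,v\in V.
\end{equation}
Fix a guide $F$, a \emph{root} $w\in V$, and a potential $b$ with values in $[0,D]$, called the \emph{base}. The \emph{tracker} $\Phi=\Phi[b]$ is defined step by step. At time $t$, it is the pointwise largest function that satisfies:
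\begin{enumerate}
\item[(T1)] $\Phi\le b$.
\item[(T2)] $\Phi(w)\le F(w)$.
\item[(T3)] $\Phi(y)\le\max\{\Phi(x)+\ell(x,y),\,F(y)\}$ for every current edge $(x,y)$.
\item[(T4)] If $t\ge1$ and $\Phi^{(t-1)}(v)<b^{(t-1)}(v)$, then $\Phi(v)\le\max\{\Phi^{(t-1)}(v),\,F(v)\}$.
\end{enumerate}
A largest solution exists, because $\min\{b,F\}$ is a solution and the solutions are closed under pointwise suprema.

We call $v$ \emph{active} if $\Phi(v)<b(v)$. Informally, the tracker is a shortest path search from $w$ that is pruned at $b$. By (T4), the value of an active vertex is not recomputed after a deletion. It rises only when the guide overtakes it.

\begin{Lem}\label{lem:tracker}
The tracker has the following properties.
\begin{enumerate}
\item $\Phi$ is monotone and $\min\{b,F\}\le\Phi\le b$. In particular $\Phi(v)\ge F(v)$ if $v$ is active.
\item For all $x,v\in V$, we have $\Phi(v)\le f(w)+d(w,v)$ and $\Phi(v)\le\Phi(x)+d(x,v)+\eta$.
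\item Let $b'\le b$ be another base and let $\Phi'=\Phi[b']$ have the same root and guide. Whenever $\Phi'(v)<b'(v)$, we have $\Phi(v)\le\Phi'(v)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Both $\min\{b,F\}$ and $\Phi^{(t-1)}$ satisfy the constraints at time $t$. This gives part 1.

For the first inequality of part 2, start from (T2) and apply (T3) and \eqref{eq:guide} along a shortest path from $w$ to $v$. For the second, suppose first that $x$ is inactive. Then $\Phi(v)\le b(v)\le b(x)+d(x,v)=\Phi(x)+d(x,v)$. If $x$ is active, then \eqref{eq:guide} and part 1 give $F(y)\le\Phi(x)+\eta+d(x,y)$ for every $y$. Now apply (T3) along a shortest path from $x$ to $v$.

For part 3, we show by induction on $t$ that $\Xi=\min\{b',\Phi\}$ satisfies the constraints defining $\Phi'$. This yields $\Phi'\ge\Xi$, which implies the claim. Constraints (T1) and (T2) are immediate. Consider (T3) for an edge $(x,y)$. If $\Xi(x)=b'(x)$, it holds because $b'$ is a potential. Otherwise $\Xi(x)=\Phi(x)$, and it follows from (T3) for $\Phi$. For (T4), suppose that $\Phi'^{(t-1)}(v)<b'^{(t-1)}(v)$. By induction,
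\[
\Phi^{(t-1)}(v)\le\Phi'^{(t-1)}(v)<b'^{(t-1)}(v)\le b^{(t-1)}(v).
\]
So (T4) applies to $\Phi$ and gives $\Xi^{(t)}(v)\le\Phi^{(t)}(v)\le\max\{\Phi'^{(t-1)}(v),F^{(t)}(v)\}$.
\end{proof}

A \emph{cell} is a pair $(v,\lambda)\in V\times\{0,\ldots,\Lambda-1\}$, and its volume is $\vol(v)$. A tracker \emph{visits} this cell if, at some time, $v$ is active and $\lambda\eta\le\Phi(v)<(\lambda+1)\eta$. The \emph{load} of a tracker is the total volume of the cells it visits.

We assume that a guide supports the following operations in $\tilde O(1)$ time each. We can read $F(v)$, and we can set or cancel an \emph{alarm} that goes off in the first step in which $F(v)$ exceeds a given number.

\begin{Lem}\label{lem:batch}
Let $b$ be an explicitly maintained base and let $B\subseteq V$. For each $w\in B$, let $F_w$ be a guide and let $\Phi_w$ be the tracker with root $w$, guide $F_w$ and base $b$. Write $\load(w)$ for its load. We can explicitly maintain a function $g$ with
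\[
\min\{b,\min_{w\in B}F_w\}\le g\le\min\{b,\min_{w\in B}\Phi_w\}.
\]
If $g(v)<b(v)$, we can name in constant time a vertex $w\in B$ with $F_w(v)\le g(v)$. Apart from $\tilde O(1)$ time per change of $b$, the total time is
\[
\tilde O\Big(m\Lambda+\sum_{w\in B}\min\{\load(w),\,n\Lambda\}\Big).
\]
\end{Lem}

\begin{proof}
We first show how to maintain each tracker exactly, dropping the subscript $w$. We store the active vertices and their values in a search tree. Each active $v$ has an alarm for $F(v)>\Phi(v)$.

For each current edge $(x,y)$ with $x$ active and $y$ inactive, we store an \emph{offer} to $y$ with key $\max\{\Phi(x)+\ell(x,y),F(y)\}$. While $w$ is inactive, we also store an offer to $w$ with key $F(w)$. Each offer has an alarm that goes off when the guide at its recipient exceeds its key. The offers to $y$ from all trackers share one heap. A further heap holds the vertices $y$ whose smallest offer is below $b(y)$, keyed by that offer. A change of $b$ thus costs $\tilde O(1)$ time.

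Initially all vertices are inactive. In each step, we remove the offers along the deleted edge, if any, and then run two phases.
\begin{enumerate}
\item For each active $v$ whose alarm went off, set $\Phi(v)=F(v)$ if $F(v)<b(v)$, and make $v$ inactive otherwise. Then correct the keys of the remaining offers whose alarms went off.
\item While some offer has a key below the base value of its recipient, accept such an offer of smallest key. Its recipient becomes active in that tracker, with the key as its value.
\end{enumerate}
Whenever a vertex changes its status or value, we rebuild that tracker's offers along its incident edges.

\paragraph{Showing that the trackers are computed correctly:}
Let $\hat\Phi$ be the function computed in step $t$, equal to $b$ at inactive vertices. If $v$ was active at time $t-1$, then (T1), (T4) and Lemma~\ref{lem:tracker}(1) give
\[
\Phi^{(t)}(v)=\min\{b^{(t)}(v),\max\{\Phi^{(t-1)}(v),F^{(t)}(v)\}\}.
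\]
This is the value that phase 1 leaves. A vertex made inactive in phase 1 has $F(v)\ge b(v)$, so phase 2 does not touch it. Hence $\hat\Phi$ and $\Phi$ agree on all previously active vertices. By (T2), (T3) and induction, each key accepted in phase 2 is at least the value of $\Phi$ at its recipient. So $\hat\Phi\ge\Phi$.

It remains to check that $\hat\Phi$ satisfies the constraints. This is clear for (T1) and (T4). Constraint (T2) holds by the above if $w$ was active before, and by the offer to $w$ otherwise. For (T3), consider an edge $(x,y)$. One of the following cases applies.
\begin{itemize}
\item $x$ ends up inactive. Then (T3) holds since $b$ is a potential.
\item $y$ was active at time $t-1$. Then $\hat\Phi(y)=\Phi(y)$, and (T3) follows from $\hat\Phi(x)\ge\Phi(x)$.
\item $x$ ends up active and $y$ inactive. Then the offer along $(x,y)$ has key at least $b(y)$.
\item $y$ is activated in phase 2 while $x$ is active. Then the accepted key is at most that of the offer along $(x,y)$.
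\item $y$ is activated in phase 2 before $x$. Accepting an offer creates only offers with larger keys, so $\hat\Phi(y)\le\hat\Phi(x)$.
\end{itemize}

\paragraph{Bounding the cost of one tracker:}
An \emph{event} at $v$ is an activation of $v$ or an increase in the value of the active vertex $v$. It costs $\tilde O(\vol(v))$, including the possible deactivation of $v$ that follows it. After an event that sets the value $z$, the next event at $v$ requires $F(v)$ to exceed $z$ first, and it sets a value of at least $F(v)$. Since $F(v)$ is a multiple of $\eta$, distinct events visit distinct cells.

Suppose that the key of an offer along $(x,y)$ is corrected in phase 1. At that moment $\Phi(x)\ge F(x)$, so \eqref{eq:guide} gives
\[
\Phi(x)+\ell(x,y)<F(y)<\Phi(x)+\ell(x,y)+\eta.
\]
This interval contains at most one multiple of $\eta$, so the correction happens at most once per offer. The offer to the root is corrected at most $\Lambda$ times. Hence the tracker costs $\tilde O(\Lambda+\load(w))$.

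\paragraph{Capping the cost:}
For each $w$ we add up the volumes of its events. If the next event would bring this sum above $n\Lambda$, we discard the tracker and call $w$ \emph{heavy}. This happens only if $\load(w)>n\Lambda$. From then on we follow $F_w(v)$ directly for all $v\in V$, using alarms, at total cost $\tilde O(n\Lambda)$.

Finally, a heap at each $v$ maintains $g(v)$ as the minimum of $b(v)$, the values $F_w(v)$ for heavy $w$, and the values $\Phi_w(v)$ of the remaining trackers in which $v$ is active. The claims about $g$ follow from Lemma~\ref{lem:tracker}(1). The time bound follows since $|B|\le m$.
\end{proof}

\section{Deterministic Decremental APSP}\label{sec:exact}

We now prove Theorem~\ref{thm:exact}. This section does not use Section~\ref{sec:pot}. Assume that $n\ge3$.

Each pair $u\ne v$ has a nondecreasing label $\delta(u,v)\in\{1,\ldots,n-1,\infty\}$. For each $u$ and $j$, a doubly linked list $L_j(u)$ holds the vertices $w$ with $\delta(u,w)=j$. New vertices are appended at its end. A balanced tree per source stores the list sizes, so that a shortest list among $L_1(u),\ldots,L_{k-1}(u)$ can be found in $O(\log n)$ time.

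A pair $(u,v)$ with finite label $k\ge2$ may own a \emph{cursor}, which consists of a position in a list $L_j(u)$ with $j<k$ and a counter. To \emph{advance} the cursor, we move it to the next entry and decrement the counter. It is \emph{exhausted} once the counter is zero or it has left the list. The pair is either \emph{pending} or \emph{settled}. If it is settled, its cursor stands on a \emph{witness} $w$ with $\delta(w,v)=k-j$, and it is registered with the pair $(w,v)$. Each list entry records the cursors standing on it.

\paragraph{Raising a pair $(x,y)$.}
First advance every cursor that stands on the entry $y$ of the list $L_{\delta(x,y)}(x)$, and the cursor of every pair registered with $(x,y)$. The owners of these cursors become pending and lose their registrations. Then discard the cursor of $(x,y)$, increase its label by one, and update the lists. Here $n-1$ increases to $\infty$. The pair $(x,y)$ is now pending, unless its label is $\infty$.

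\paragraph{Processing a pending pair $(u,v)$ with label $k$.}
If the pair has no cursor, choose a shortest list $L_j(u)$ with $1\le j<k$. Create a cursor at its head, with counter $|L_j(u)|$. Advance the cursor until it is exhausted or stands on a vertex $w$ with $\delta(w,v)=k-j$. In the first case, raise $(u,v)$. In the second, $(u,v)$ becomes settled with witness $w$.

\medskip
Initially, edges have label $1$ and all other pairs are pending with label $2$. When an edge is deleted, we raise its pair. After the initialization and after each deletion, we repeatedly process a pending pair of smallest label until none is left.

\paragraph{Correctness:}
By construction, pairs with label $1$ are edges, and each settled pair has a witness $w$ with $\delta(u,w)+\delta(w,v)=\delta(u,v)$. We show that $\delta\le d$ is maintained.

Suppose that $\delta\le d$ and that no pair with label below $k$ is pending. Induction on the label gives $d(x,y)\le\delta(x,y)$ whenever $\delta(x,y)<k$. Therefore
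\begin{equation}\label{eq:exact}
\delta(x,y)=d(x,y)\qquad\text{whenever }\delta(x,y)<k\text{ or }d(x,y)<k.
\end{equation}
Raising a deleted edge preserves $\delta\le d$. So suppose that $(u,v)$, with label $k$, is raised because its cursor in $L_j(u)$ is exhausted, and assume for contradiction that $d(u,v)=k$. Let $w$ be the vertex at distance $j$ from $u$ on a current shortest $u$-to-$v$ path.

When the cursor was created, this path existed and $d(u,v)\ge\delta(u,v)=k$. So it has been a shortest path ever since, with $d(u,w)=j$ and $d(w,v)=k-j$. By \eqref{eq:exact}, the labels of $(u,w)$ and $(w,v)$ had these values when the cursor was created. They have not changed, as $\delta\le d$. Thus $w$ has stayed in $L_j(u)$, and the cursor never advances from $w$. Each advance passes a different entry that preceded $w$ in the original list, and there are fewer such entries than the initial counter. So the cursor is not exhausted, a contradiction.

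Once no pair is pending, \eqref{eq:exact} with $k=n$ gives $\delta=d$.

\paragraph{Running time:}
Raising a pair with label $k$ makes only pairs with larger labels pending. Hence we can keep the pending pairs in buckets by label and sweep the buckets once per step. The sweeps take $O(mn)=O(n^3)$ time.

For each pair and each label $k\ge2$, creating the cursor and raising the pair cost $O(\log n)$, not counting advances. The counter starts at no more than $n/(k-1)$. Each advance costs $O(1)$, including the processing it triggers. The total is
\[
O\Big(n^3+n^2\sum_{k=2}^{n-1}\Big(\log n+\frac n{k-1}\Big)\Big)=O(n^3\log n).
\]
We store $O(1)$ words per pair.

\paragraph{Reporting paths:}
Split $(u,v)$ at its witness and recurse on the two halves. The recursion tree is binary and its leaves are the edges of a shortest path. This proves Theorem~\ref{thm:exact}.

\section{Randomized Decremental APSP}\label{sec:rand}

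In this section we prove Theorem~\ref{thm:main} for $W=O(n/\eps)$. Appendix~\ref{app:weights} removes this restriction by standard rounding.

\subsection{High-level description}

For each source $u$ and each scale $D_i=(3/2)^i$, we maintain a potential $p_i(u,\cdot)$ that approximates $\min\{d(u,\cdot),D_i\}$ from below. A path of length at most $D_i$ splits into a prefix of length at most $D_i/3$, one edge ending in a witness $w$, and a suffix of length at most $D_{i-1}$. Scale $i-1$ estimates the prefix and the suffix, and these estimates form the guide of $w$.

We cannot afford to compute the minimum of all $n$ guides. Instead we compute a function that is not much smaller than this minimum and not larger than the true distances. It is built one batch of witnesses at a time. Each batch runs trackers against the potential left by the previous batch, and the result is repaired into a new potential.

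\subsection{The data structure}

Let $I=\lceil\log_{3/2}(2nW)\rceil$ and $J=\lceil\log_2n\rceil+1$. The seed consists of independent sets $B_{i,u,j}\subseteq V$ for $1\le i\le I$, $u\in V$ and $1\le j\le J$. Each vertex belongs to $B_{i,u,j}$ independently with probability $2^{j-J}$. In particular $B_{i,u,J}=V$. Set
\[
\kappa=J(\sigma+2)+\sigma+3,\qquad \Lambda=3\lceil2I\kappa/\eps\rceil=\tilde O(1/\eps),\qquad \gamma_i=2i\kappa/\Lambda .
\]
Then $\gamma_i\le\eps/3\le1/6$ for all $i\le I$. We will maintain the following.

\begin{Inv}\label{inv}
For all $0\le i\le I$ and $u,v\in V$:
\begin{enumerate}
\item $p_i(u,\cdot)$ is a potential with values in $[0,D_i]$, and $p_i(u,u)=0$.
\item If $p_i(u,v)<(1-\gamma_i)D_i$, we can report a $u$-to-$v$ walk of length at most $p_i(u,v)/(1-\gamma_i)$.
\end{enumerate}
\end{Inv}

The invariant holds for $i=0$ with $p_0(u,u)=0$ and $p_0(u,v)=1$ for $v\ne u$. In every time step, the scales are updated in increasing order.

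Fix $i\ge1$ and a source $u$. We use Section~\ref{sec:pot} with $D=D_i$ and $\eta=D/\Lambda$. Note that $D/3$ is a multiple of $\eta$ and that $D_{i-1}=2D/3$. Abbreviate $p=p_{i-1}$, $\bar p=\lfloor p\rfloor_\eta$ and $B_j=B_{i,u,j}$.

\paragraph{Guides.}
Let $a(u)=D/3$. For $w\ne u$, let
\begin{align*}
c(w)&=\min\{\bar p(u,x)+\ell(x,w):(x,w)\in E,\ \bar p(u,x)\le D/3\},\\
a(w)&=\min\{D,\max\{D/3,\lfloor c(w)\rfloor_\eta\}\},
\end{align*}
where $\min\emptyset=\infty$. Each $a(w)$ is a nondecreasing multiple of $\eta$. So $f_w=\min\{D,a(w)+p(w,\cdot)\}$ is a potential with $f_w(w)=a(w)$. The guide of $w$ is
\[
F_w=\lfloor f_w\rfloor_\eta=\min\{D,a(w)+\bar p(w,\cdot)\}.
\]
Guides are not stored explicitly. Appendix~\ref{app:alarms} implements their alarms. We write $\Phi_w[b]$ for the tracker with root $w$, guide $F_w$ and base $b$. It is defined for every $w\in V$, whether or not we compute it.

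\paragraph{Batches.}
Let $b_0$ be the constant $D$. For $j=1,\ldots,J$ in this order, let $g_j$ be the function maintained by Lemma~\ref{lem:batch} for the base $b_{j-1}$ and the set $B_j$, and let
\[
b_j=\Repair(g_j-2\eta).
\]

\paragraph{The new potential.}
Let $h(v)=b_J(v)$ if $b_J(v)>D/3$, and $h(v)=0$ otherwise. We maintain
\[
q=\Repair(h),\qquad p_i(u,\cdot)=\max\{p(u,\cdot),q\}.
\]

\paragraph{Queries.}
We answer $\tilde d(u,v)=p_I(u,v)/(1-\gamma_I)$ if $p_I(u,v)\le nW$, and $\tilde d(u,v)=\infty$ otherwise.

\subsection{Correctness}

This subsection holds for every seed. Assume Invariant~\ref{inv} for scale $i-1$, and define
\[
\Psi_j=\min\{b_{j-1},\min_{w\in B_j}\Phi_w[b_{j-1}]\}\ge0.
\]

\begin{Lem}\label{lem:sandwich}
For $1\le j\le J$, we have $g_j-\theta-2\eta\le b_j\le\max\{0,\Psi_j-\eta\}$. In particular $b_j\le\Psi_j\le b_{j-1}$.
\end{Lem}

\begin{proof}
The lower bound is Lemma~\ref{lem:repair}(1). By Lemma~\ref{lem:tracker}, $\Psi_j$ is monotone and satisfies $\Psi_j(v)\le\Psi_j(x)+d(x,v)+\eta$. Therefore
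\[
\Psi^*(v)=\min_{x\in V}\big(\Psi_j(x)+d(x,v)\big)
\]
is a potential with $\Psi_j-\eta\le\Psi^*\le\Psi_j$. Since $g_j\le\Psi_j$, the potential $H=\max\{0,\Psi^*-\eta\}$ is at least $\max\{0,g_j-2\eta\}$. Lemma~\ref{lem:repair}(2) gives $b_j\le H\le\max\{0,\Psi_j-\eta\}$.
\end{proof}

\paragraph{Showing part 1 of the invariant:}
Since $B_J=V$, Lemmas~\ref{lem:sandwich} and~\ref{lem:tracker}(2) give $b_J(v)\le a(w)+d(w,v)$ for all $v$ and $w$. We claim that
\[
b_J(v)\le\max\{D/3,d(u,v)\}.
\]
For $v=u$, take $w=u$. Otherwise we may assume that there is a shortest path from $u$ to $v$. Let $w$ be its first vertex with $d(u,w)>D/3$, or let $w=v$ if there is none. The predecessor $x$ of $w$ has $\bar p(u,x)\le d(u,x)\le D/3$. Hence $a(w)\le\max\{D/3,d(u,w)\}$, and the claim follows in both cases.

It follows that $h\le\min\{d(u,\cdot),D\}$. The right-hand side is a potential, so by Lemma~\ref{lem:repair}(2) it also bounds $q$. Thus $q(u)=0$, and part 1 holds for scale $i$.

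\paragraph{Showing part 2 of the invariant:}
Let $\gamma=\gamma_{i-1}$ and $\Delta=\kappa\eta=J(\theta+2\eta)+\theta+3\eta$, so that $\gamma_i=\gamma+2\Delta/D$. Let $\pi=p_i(u,v)$ and suppose that $\pi<(1-\gamma_i)D$. Then
\begin{equation}\label{eq:room}
\pi+\Delta<(1-\gamma)D.
\end{equation}
If $p(u,v)<(1-\gamma)D_{i-1}$, the walk from scale $i-1$ is short enough. So assume that
\begin{equation}\label{eq:far}
p(u,v)\ge(1-\gamma)D_{i-1}>D/2.
\end{equation}
Then $\pi>D/2$, and $b_J(v)\le\max\{D/3,h(v)\}\le\max\{D/3,q(v)+\theta\}\le\pi+\theta$.

If $g_j(v)=b_{j-1}(v)$, then $b_{j-1}(v)\le b_j(v)+\theta+2\eta$ by Lemma~\ref{lem:sandwich}. This cannot happen for every $j$, since it would give $D=b_0(v)\le\pi+\Delta$. Take the largest $j$ with $g_j(v)<b_{j-1}(v)$. Lemma~\ref{lem:batch} names a vertex $w$ with
\begin{equation}\label{eq:witness}
F_w(v)\le g_j(v)\le b_J(v)+J(\theta+2\eta)\le\pi+\Delta-3\eta.
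\end{equation}
By \eqref{eq:room} this is less than $D$, so $F_w(v)=a(w)+\bar p(w,v)$ and $a(w)<D$. As $a(w)\ge D/3$,
\[
p(w,v)<F_w(v)+\eta-D/3<(1-\gamma)D-D/3\le(1-\gamma)D_{i-1}.
\]
Comparing with \eqref{eq:far} shows that $w\ne u$. Hence $c(w)<a(w)+\eta$. Let $(x,w)$ be an edge attaining $c(w)$. Then $p(u,x)<D/3+\eta\le D/2<(1-\gamma)D_{i-1}$.

Scale $i-1$ therefore supplies walks from $u$ to $x$ and from $w$ to $v$. Join them by the edge $(x,w)$. By \eqref{eq:witness}, the result has length at most
\[
\frac{p(u,x)+\ell(x,w)+p(w,v)}{1-\gamma}\le\frac{F_w(v)+3\eta}{1-\gamma}\le\frac{\pi+\Delta}{1-\gamma}\le\frac{(1+2\Delta/D)\,\pi}{1-\gamma}\le\frac{\pi}{1-\gamma_i}.
\]
This proves the invariant.

\paragraph{Answering queries:}
If $v$ is reachable from $u$, then $p_I(u,v)\le d(u,v)\le nW$. Conversely, if $p_I(u,v)\le nW$, then part 2 applies because $D_I\ge2nW$, and it yields a walk of length at most $\tilde d(u,v)$. Hence
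\[
d(u,v)\le\tilde d(u,v)\le d(u,v)/(1-\eps/3)\le(1+\eps)d(u,v).
\]
Each call of the reporting procedure takes $O(J)$ time. It either makes one call on the next lower scale, or outputs an edge and makes two such calls. So reporting takes $O(IJ)=\tilde O(1)$ time per edge.

\subsection{Running time}

Fix $i$ and $u$ again. Each value $\bar p(u,x)$ changes at most $\Lambda$ times. With a heap over the incoming edges of each vertex, maintaining $c$ and $a$ takes $\tilde O(m\Lambda)$ time. By Lemma~\ref{lem:repair}, each $b_j$ changes $O(m\Lambda)$ times and $p_i(u,\cdot)$ changes $O(Im\Lambda)$ times. Define
\[
Y_{i,u,j}=\sum_{w\in B_j}\min\{\load(w),n\Lambda\},
\]
where $\load(w)$ is the load of $\Phi_w[b_{j-1}]$. By Lemmas~\ref{lem:repair} and~\ref{lem:batch}, the total update time is
\begin{equation}\label{eq:time}
\tilde O\Big(mn\Lambda+\sum_{i,u,j}Y_{i,u,j}\Big).
\end{equation}

An \emph{input} consists of the initial list of weighted edges and the sequence of deletions. Queries do not change the state, so the input and the seed determine the whole execution. Until the last paragraph of this section, we fix an input and let the seed be random.

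For $j\ge2$, define a \emph{range} for each cell $(v,\lambda)$ and each time $t$:
\[
R(v,\lambda,t)=\{w\in V:\Phi_w[b_{j-2}]^{(t)}(v)<(\lambda+1)\eta\}.
\]
There are at most $N=n\Lambda(m+1)$ ranges. They are determined by the samples of the lower scales and by $B_1,\ldots,B_{j-2}$. In particular, they are independent of $B_{j-1}$ and $B_j$.

\begin{Lem}\label{lem:range}
Let $j\ge2$ and suppose that some tracker of batch $j$ visits the cell $(v,\lambda)$. Then there is a range that is disjoint from $B_{j-1}$ and contains every $w\in B_j$ whose tracker visits this cell.
\end{Lem}

\begin{proof}
At the time of any visit we have $b_{j-1}(v)>\lambda\eta$. Let $t_0$ be the first time at which this inequality holds. We show that $R=R(v,\lambda,t_0)$ has both properties.

At time $t_0$, Lemma~\ref{lem:sandwich} gives $0\le\lambda\eta<b_{j-1}(v)\le\max\{0,\Psi_{j-1}(v)-\eta\}$. So $\Psi_{j-1}(v)>(\lambda+1)\eta$ at that time. By the definition of $\Psi_{j-1}$, no vertex of $B_{j-1}$ lies in $R$.

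Now let $w\in B_j$ visit the cell at time $t\ge t_0$. Since $b_{j-1}\le b_{j-2}$, parts 1 and 3 of Lemma~\ref{lem:tracker} give
\[
\Phi_w[b_{j-2}]^{(t_0)}(v)\le\Phi_w[b_{j-2}]^{(t)}(v)\le\Phi_w[b_{j-1}]^{(t)}(v)<(\lambda+1)\eta.
\]
Thus $w\in R$.
\end{proof}

Let $k=\lceil M/n\rceil\le4m/n$. For $j\ge2$, let $Z_{i,u,j}$ be the maximum of $|U\cap B_j|$ over all sets $U$ that are unions of at most $k$ ranges and are disjoint from $B_{j-1}$. Let $Z_{i,u,1}=|B_1|$. The next lemma is where the cap $n\Lambda$ is used: it allows $k$ cells to account for the cost of an entire batch.

\begin{Lem}\label{lem:compress}
For every seed, $Y_{i,u,j}\le2n\Lambda\,Z_{i,u,j}$.
\end{Lem}

\begin{proof}
This is immediate for $j=1$, so let $j\ge2$. For the purpose of the proof, draw $k$ cells independently, each with probability proportional to its volume. The cells have total volume $M\Lambda$. So the tracker of $w\in B_j$ visits at least one drawn cell with probability
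\[
1-\Big(1-\frac{\load(w)}{M\Lambda}\Big)^k\ge1-\exp\Big(-\frac{\load(w)}{n\Lambda}\Big)\ge\frac12\min\Big\{1,\frac{\load(w)}{n\Lambda}\Big\}.
\]
Hence, for some choice of $k$ cells, at least $Y_{i,u,j}/(2n\Lambda)$ trackers visit one of them. By Lemma~\ref{lem:range}, the roots of these trackers lie in a union of at most $k$ ranges that avoids $B_{j-1}$.
\end{proof}

Order the sets of the seed lexicographically by $(i,u,j)$.

\begin{Lem}\label{lem:moment}
Condition on any outcome of the sets that precede $B_{i,u,\max\{j-1,1\}}$. Then
\[
\mathbb E\big[(3/2)^{Z_{i,u,j}}\big]\le(N+1)^k.
\]
\end{Lem}

\begin{proof}
For $j=1$, the sampling probability is at most $1/n$. The expectation is then at most $(1+1/(2n))^n<2$.

For $j\ge2$, the conditioning fixes the ranges. The sets $B_{j-1}$ and $B_j$ are sampled independently, with probabilities $\rho=2^{j-1-J}$ and $2\rho$. For any fixed set $U$,
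\[
\mathbb E\big[\mathbf 1[U\cap B_{j-1}=\emptyset]\cdot(3/2)^{|U\cap B_j|}\big]=(1-\rho)^{|U|}(1+\rho)^{|U|}\le1.
\]
Sum this over all unions $U$ of at most $k$ ranges. There are at most $(N+1)^k$ of them.
\end{proof}

Let $S$ be the sum of the variables $Z_{i,u,j}$ with odd $j$, or the sum of those with even $j$. Each $Z_{i,u,j}$ is determined by the sets up to and including $B_{i,u,j}$. So when Lemma~\ref{lem:moment} is applied to one term of $S$, its conditioning fixes all earlier terms. It follows that $\mathbb E[(3/2)^S]\le(N+1)^{knIJ}$. By Markov's inequality, for every $x>0$,
\begin{equation}\label{eq:tail}
\Pr\big[S\ge knIJ\log_{3/2}(N+1)+x\big]\le(2/3)^x.
\end{equation}
Since $kn\le4m$, the threshold is $\tilde O(m)+x$.

\paragraph{All inputs at once:}
For a given $m$, the number of inputs is at most
\[
K_m=(n^2W+1)^m(m+1)^m.
\]
Apply \eqref{eq:tail} with $x=\log_{3/2}(4m^22^nK_m)=\tilde O(m)$. Take a union bound over both parities, all inputs and all $m$. The failure probability is at most
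\[
\sum_{m\ge1}\frac{2K_m}{4m^22^nK_m}\le2^{-n}.
\]
For every other seed, $\sum_{i,u,j}Z_{i,u,j}=\tilde O(m)$ on \emph{every} input. Lemma~\ref{lem:compress} and \eqref{eq:time} then bound the total update time by $\tilde O(mn\Lambda)=\tilde O(mn/\eps)$. The seed takes $O(n^2IJ^2)=\tilde O(n^2)$ random bits. Together with Appendix~\ref{app:details}, this proves Theorem~\ref{thm:main}.

\begin{thebibliography}{EFPW21}\small

\bibitem[Adl78]{Adl78} L.~Adleman. Two theorems on random polynomial time. In \emph{FOCS}, 1978.

\bibitem[AIMN91]{AIMN91} G.~Ausiello, G.~F.~Italiano, A.~Marchetti-Spaccamela and U.~Nanni. Incremental algorithms for minimal length paths. \emph{J.~Algorithms} 12(4), 1991.

\bibitem[Awe85]{Awe85} B.~Awerbuch. Complexity of network synchronization. \emph{J.~ACM} 32(4), 1985.

\bibitem[BHS07]{BHS07} S.~Baswana, R.~Hariharan and S.~Sen. Improved decremental algorithms for maintaining transitive closure and all-pairs shortest paths. \emph{J.~Algorithms} 62(2), 2007.

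\bibitem[BKM+22]{BKM22} A.~Beimel, H.~Kaplan, Y.~Mansour, K.~Nissim, T.~Saranurak and U.~Stemmer. Dynamic algorithms against an adaptive adversary: generic constructions and lower bounds. In \emph{STOC}, 2022.

\bibitem[Ber16]{Ber16} A.~Bernstein. Maintaining shortest paths under deletions in weighted directed graphs. \emph{SIAM J.~Comput.} 45(2), 2016. Preliminary version in \emph{STOC}, 2013.

\bibitem[CS89]{CS89} K.~L.~Clarkson and P.~W.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput.\ Geom.} 4, 1989.

\bibitem[Coh97]{Coh97} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J.~Comput.\ Syst.\ Sci.} 55(3), 1997.

\bibitem[CMY11]{CMY11} G.~Cormode, S.~Muthukrishnan and K.~Yi. Algorithms for distributed functional monitoring. \emph{ACM Trans.\ Algorithms} 7(2), 2011.

\bibitem[CLMW26]{CLMW26} B.~Cui, H.~Li, X.~Miao and H.~Wang. Partially dynamic single-source shortest paths in almost-linear time. arXiv:2610.07468, 2026.

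\bibitem[EFPW21]{EFPW21} J.~Evald, V.~Fredslund-Hansen, M.~Probst Gutenberg and C.~Wulff-Nilsen. Decremental APSP in unweighted digraphs versus an adaptive adversary. In \emph{ICALP}, 2021. Also arXiv:2010.00937, titled \emph{Decremental APSP in directed graphs versus an adaptive adversary}.

\bibitem[ES81]{ES81} S.~Even and Y.~Shiloach. An on-line edge-deletion problem. \emph{J.~ACM} 28(1), 1981.

\bibitem[GK25]{GK25} A.~Górkiewicz and A.~Karczmarz. On incremental approximate shortest paths in directed graphs. In \emph{ICALP}, 2025.

\bibitem[HKN16]{HKN16} M.~Henzinger, S.~Krinninger and D.~Nanongkai. Dynamic approximate all-pairs shortest paths: breaking the $O(mn)$ barrier and derandomization. \emph{SIAM J.~Comput.} 45(3), 2016.

\bibitem[HKNS15]{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.

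\bibitem[KL19]{KL19} A.~Karczmarz and J.~Łącki. Reliable hubs for partially-dynamic all-pairs shortest paths in directed graphs. In \emph{ESA}, 2019.

\bibitem[KL20]{KL20} A.~Karczmarz and J.~Łącki. Simple label-correcting algorithms for partially dynamic approximate shortest paths in directed graphs. In \emph{SOSA}, 2020.

\bibitem[Kin99]{King99} V.~King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. In \emph{FOCS}, 1999.

\bibitem[Mad10]{Mad10} A.~Madry. Faster approximation schemes for fractional multicommodity flow problems via dynamic graph algorithms. In \emph{STOC}, 2010.

\bibitem[TZ05]{TZ05} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J.~ACM} 52(1), 2005.

\end{thebibliography}

\appendix

\section{Related Work}\label{app:related}

\paragraph{Undirected APSP.}
For undirected unweighted graphs, Henzinger, Krinninger and Nanongkai~\cite{HKN16} obtained $\tilde O(mn/\eps)$ total time deterministically.

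\paragraph{Incremental APSP.}
Under insertions, exact distances in unweighted directed graphs can be maintained in $O(n^3\log n)$ total time~\cite{AIMN91}. Theorem~\ref{thm:exact} matches this bound under deletions. Combinatorial structures for incremental approximate APSP against an adaptive adversary appear in~\cite{KL19,GK25}, and~\cite{CLMW26} achieves $m^{1+o(1)}n\log W/\eps$ in that setting as well.

\paragraph{Adaptive Adversaries.}
A common approach is to conceal the random bits. One can make the answers independent of them, as in~\cite{EFPW21}, or protect them by differential privacy~\cite{BKM22}. Our answers may depend on the seed in any way, since a good seed has no slow input.

\section{Implementation Details}\label{app:details}

\subsection{Alarms}\label{app:alarms}

We use the halving technique from distributed threshold monitoring~\cite{CMY11}. Recall that $F_w(v)=\min\{D,\alpha+\beta\}$, where $\alpha=a(w)$ and $\beta=\bar p(w,v)$ are stored, nondecreasing multiples of $\eta$. An alarm for $F_w(v)>z$ with $z\ge D$ never goes off. Otherwise, let $r\ge1$ be the number of further increments of size $\eta$ needed for $\alpha+\beta$ to exceed $z$.

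Place a trigger on each of $\alpha$ and $\beta$, at $\lceil r/2\rceil\eta$ above its current value. The triggers on each stored value are kept in a heap. While neither trigger is reached, the sum has grown by at most $(r-1)\eta$. When one is reached, we remove both. We then either sound the alarm or start again with a new value $r'\le r/2$. An alarm thus uses $O(\log\Lambda)$ heap operations.

\subsection{Arbitrary weights}\label{app:weights}

Let $\eps'=\eps/3$. For each integer $s$ with $0\le s\le\log_2(nW)$, let $\mu_s=\eps'2^s/n$. Form $G_s$ by keeping the edges of weight at most $2^{s+2}$ and replacing each weight $\ell$ by $\lceil\ell/\mu_s\rceil\le\lceil4n/\eps'\rceil$. Run the structure of Section~\ref{sec:rand} on each $G_s$ with accuracy $\eps'$. All copies use the same seed. A good seed is good for all of them, since it is good for every input.

For a pair $u\ne v$, let $e_s$ be $\mu_s$ times its estimate in $G_s$. This value never decreases. The walk reported in $G_s$ has length at most $e_s$ in $G$, so $e_s\ge d(u,v)$. If $2^s\le d(u,v)\le2^{s+2}$, then
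\[
e_s\le(1+\eps')(d(u,v)+n\mu_s)\le(1+\eps')^2d(u,v)\le(1+\eps)d(u,v).
\]
We answer queries using the least $s$ with $e_s\le2^{s+2}$, and answer $\infty$ if there is none. If $d(u,v)$ is finite, then $\lfloor\log_2d(u,v)\rfloor$ qualifies. The chosen $s$ therefore satisfies $2^s\le d(u,v)\le e_s\le2^{s+2}$, and the displayed bound applies.

The chosen index never decreases, so one pointer per pair maintains it, and distance queries take constant time. There are $O(\log(nW))$ copies, which gives total update time $\tilde O(mn\log W/\eps)$.

\end{document}
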